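\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\def\cF{\mathcal F}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\cQ{\mathcal Q}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\fm{\mathfrak m}\def\fs{\mathfrak s}\def\sm{\mathsf m}
\def\virt{^{\mathrm{vir}}}
\def\Res{\operatorname{Res}}\def\CT{\operatorname{CT}}\def\ch{\operatorname{ch}}
\def\CPb{\overline{\mathbb{CP}}{}^2}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newtheorem{ques}[prop]{Question}
\newtheorem{defi}[prop]{Definition}

\title{Castelnuovo's inequality holds for symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

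\begin{document}
\begin{abstract}
We prove that a closed symplectic four-manifold whose minimal model is not ruled has nonnegative holomorphic Euler characteristic. The main tool is a symplectic version of Mochizuki's formula, valid for any first Betti number, which we evaluate in closed form in arbitrarily large rank.
\end{abstract}
\maketitle

\section{Introduction}

A theorem of Castelnuovo says that a smooth projective surface with $\chi(\mathcal O_X)<0$ is birationally ruled. The classical proof uses holomorphic 1-forms, and so does the proof by generic vanishing (\cite{GL}). In this paper we prove the theorem for symplectic four-manifolds (Theorem \ref{main} below), by comparing Seiberg-Witten invariants with Donaldson invariants of very large rank.

Let $X$ be a closed connected symplectic four-manifold with canonical class $K$, Euler number $e$ and signature $\sigma$. Its holomorphic Euler characteristic is
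\[\chi=\tfrac14(e+\sigma)=\tfrac1{12}(K^2+e)=\tfrac12(1-b_1+b^+).\]
In 1995, Gompf (\cite{Go}) showed that $\pi_1(X)$ can be any finitely presented group, and asked whether $e<0$ forces $X$ to be a blown-up ruled surface. In 1996, Taubes (\cite{T2}) and Liu (\cite{Liu}) proved that $K^2\ge0$ when $X$ is minimal and not ruled. A positive answer to Gompf's question would therefore give $\chi\ge0$. When $K$ is torsion, this inequality is a theorem of Bauer (\cite{Ba}) and T.-J. Li (\cite{Li1}). See \cite{BK,BL,Li2} for its place in the geography problem.

In 1994, Witten (\cite{Wi}) conjectured a formula for the Donaldson invariants of rank 2 in terms of Seiberg-Witten invariants. Mari\~no and Moore (\cite{MM}) extended the conjecture to all ranks, and explicit versions were proposed in \cite{GK,G2}. For projective surfaces, Mochizuki (\cite{Mo}) expressed the Donaldson invariants of any rank as iterated residues weighted by virtual counts of divisors. Chang and Kiem (\cite{CK}), completing the work of \cite{DKO}, identified these counts with Seiberg-Witten invariants for every $b_1$. G\"ottsche, Nakajima and Yoshioka (\cite{GNY}) evaluated the residue in rank 2 when $b_1=0$, and \cite{CK} asks what happens when $b_1>0$. Without a complex structure, one has the monopole cobordism of Pidstrigach and Tyurin (\cite{PT}). It was developed in rank 2 by Feehan and Leness (\cite{FL}) under a gluing hypothesis, and in higher rank by Zentner (\cite{Ze}).

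The case $b_1>0$ is the one in which such formulas restrict $\chi$ from below. Our main result is the following.

\begin{theo}\label{main}
Let $X$ be a closed connected symplectic four-manifold which is not an $S^2$-bundle over a surface of genus at least two, or a blow-up of one. Then $\chi\ge0$. Equivalently, $e+\sigma\ge0$ and $b^+\ge b_1-1$.
\end{theo}

\begin{coro}
A minimal symplectic four-manifold with $K^2=0$ has $e\ge0$ and $\sigma\le0$.
\end{coro}

Indeed $e=12\chi$ and $\sigma=-8\chi$ in this case. So Gompf's conjecture and the Bogomolov-Miyaoka-Yau inequality hold in Kodaira dimension one, and the list of invariants realized in \cite{BL} is complete.

We deduce Theorem \ref{main} from an explicit formula, stated precisely as Theorem \ref{closed}.

\begin{theo}\label{second}
Let $X$ be a minimal symplectic four-manifold with $b^+>1$, and let $N\ge4$. The integrals over the space of rank $N$ instantons with $N-1$ suitably twisted harmonic spinors are constant terms of an explicit rational function in $N-1$ variables, built from the Seiberg-Witten invariants of $X$.
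\end{theo}

The instanton moduli space of rank $N$ and charge $\kappa$ has complex virtual dimension $2N\kappa-(N^2-1)\chi$, and it is empty for $\kappa<0$. If $\chi<0$, the rational function must therefore vanish at the origin to order about $N^2|\chi|$. We show that this is impossible for large $N$.

The proof of Theorem \ref{second} has three steps. In \S\ref{s3} we attach to a sum of line bundles a power series which records all bubbling. We prove that it depends only on characteristic numbers, a statement of the kind conjectured by Kotschick and Morgan (\cite{KoM}). We never describe a neighborhood of an ideal connection, and we glue only in problems of virtual dimension zero. In \S\ref{s4} we prove the analogue of Mochizuki's formula by splitting off one line bundle at a time. That summands of higher rank should not contribute was predicted in \cite{Ze}. In \S\ref{s5} we determine the series from blow-ups and elliptic surfaces. The use of blow-ups for this purpose goes back to G\"ottsche (\cite{G1}) and Nakajima-Yoshioka (\cite{NY}). The soliton determinants which solve our equations appear in \cite{EGM}, and the transfer of a residue to another pole is the method of \cite{GNY}.

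Our method does not settle the stronger conjectures for $K^2>0$.

\begin{ques}
Does every minimal symplectic four-manifold with $K^2>0$ and $b^+>1$ satisfy $e\ge0$, or even $K^2\le9\chi$?
\end{ques}

\section{Localization of virtual cycles on Uhlenbeck spaces}\label{s2}

In this section we construct the virtual cycles that we need and record their localization properties. Throughout, $N=n+1\ge4$.

\subsection{Configurations}
Let $X$ be a closed connected oriented Riemannian four-manifold. Fix $Spin^c$ structures $\fs_1,\dots,\fs_n$ and a hermitian line bundle $\Lambda$, all with connections. A \emph{configuration} $y$ consists of a hermitian bundle $E$ of rank $N$ with $\det E=\Lambda$, a unitary connection $A$, and positive spinors $\psi_j$ of $\fs_j\otimes E$. We require $\det A$ to differ from the given connection by a coexact form $\alpha$. Gauge transformations have determinant one. All fields are of class $L^s_1\subset C^0$ for a fixed $s>4$. The \emph{charge} is $\kappa=c_1(E)^2/2N-\ch_2(E)$.

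We say that $y_i\to y$ \emph{weakly} if the spinors are uniformly bounded and, after bundle isomorphisms, $y_i\to y$ uniformly on compact subsets of the complement of a finite set. The finite set is not recorded. Let $\cY_R$ be the set of isomorphism classes of configurations of charge at most a fixed $\kappa$ with $\|F_A^+\|_{L^\infty},\|D_A\psi_j\|_{L^\infty},\|\psi_j\|_{L^2}\le R$.

\begin{lemm}\label{cpt}
Every sequence in $\cY_R$ has a subsequence converging weakly in $\cY_R$. The charge cannot increase in the limit, and if it is preserved the convergence is uniform on $X$. Parallel subbundles subconverge to a parallel subbundle of the same rank and first Chern class.
\end{lemm}
\begin{proof}
The Weitzenb\"ock formula, Kato's inequality and Moser iteration bound $\|\psi_j\|_{L^\infty}$. The Chern-Weil formula bounds $\|F_A\|_{L^2}$. Now apply Uhlenbeck's compactness and extension theorems (\cite{U1,U2}; see \cite[\S3]{Kr}). Since $F_A^+$ cannot concentrate, each concentration point lowers the charge. Parallel projections are locally equicontinuous away from these points, and their limits extend across them. Removing points does not change $H^2$.
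\end{proof}

\begin{defi}
A gauge equivariant rule assigning to $y$ a number, or a continuous section of a bundle built from $E$ and fixed bundles, is \emph{admissible} if it is smooth for the $C^0$ topologies, and its values along a weakly convergent sequence are bounded and converge almost everywhere.
\end{defi}

The spinors are admissible. Admissibility is preserved by pointwise smooth operations, by integration, and by parallel transport along the tracks of an isotopy or along minimal geodesics, because almost every such path misses a given finite set. These are the holonomy perturbations of \cite[\S3]{Kr}.

Let $w_a$ be the transports of the components of the spinors along a countable dense set of isotopies. The numbers $\int f\langle w_a,w_b\rangle$, with $f\in C^\infty(X)$, determine the parallel subbundle spanned by the $w_a$, together with its connection and spinors. Call $y$ \emph{spanned} if this subbundle has corank at most one. Then $y$ has trivial stabilizer, and the $w_a$ and their cross products span $E$. By Lemma \ref{cpt}, countably many admissible functions embed the spanned part of $\cY_R$ in $\RR^\infty$ as a locally compact set. The same holds if $y$ carries further sections of $E$, such as the framings of \S\ref{s3}, and these are used along with the spinors.

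\subsection{Virtual cycles}
Let $\cH^+$ be the space of imaginary self-dual harmonic forms. We consider equations
\begin{equation}\label{eq}
F_A^+=\tau+p,\qquad D_A\psi_j=q_j,\qquad f=0
\end{equation}
on a weakly open set of spanned configurations of charge at most $\kappa$. The unknowns are $y$, a scalar $\tau\in\cH^+$ and finitely many real parameters. The terms $p,q_j,f$ are admissible, $p$ and $q_j$ are bounded, and $f$ has finitely many components. If the trace part of \eqref{eq} is $d^+\alpha=\tau$, then $\alpha=\tau=0$ and we may drop it.

On each charge level, \eqref{eq} is Fredholm modulo gauge. Lowering the charge by one lowers the index by
\begin{equation}\label{drop}4N-2n=2N+2.\end{equation}
We orient the different levels compatibly by excision, using the complex orientation for an instanton on $\CC^2$. If $X$ is almost complex, all the operators have complex symbols and we use the complex orientations, which are compatible in this sense (\cite{D1}).

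Suppose that \eqref{eq} is equivariant under $T=U(1)^n$, whose $j$-th factor rotates $\psi_j$. Let $\cZ$ be the space of solutions and let $S_M=(S^{2M+1})^n$.

\begin{prop}
There is a virtual cycle $[\cZ]\virt$, that is, a compatible system of rational Borel-Moore classes on the spaces $\cZ\times_TS_M$. It commutes with restriction to open sets, products, deformations, and imposing further equations.
\end{prop}
\begin{proof}
The action on $S_M$ is free. So equivariant admissible terms depending on a point of $S_M$ span a dense subspace of the target of \eqref{eq} at each point. By the Sard-Smale theorem, a small generic rapidly convergent sum of them makes every level a manifold of the expected dimension. By \eqref{drop}, the fundamental class of the top level extends uniquely to a Borel-Moore class of the union of all levels.

By Lemma \ref{cpt}, over any compact set the perturbed solutions lie in a prescribed neighborhood of $\cZ$. A compactly supported \v Cech class of $\cZ\times_TS_M$ extends to such a neighborhood, and we evaluate it on the perturbed cycle. A generic path of perturbations shows that the value is well defined and deformation invariant. The other properties hold for the perturbed cycles.
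\end{proof}

\subsection{Localization}\label{s23}
Let $T'\subset T$ be a subtorus, with a complement $T''$ up to isogeny. Let $\cF$ be a compact open $T$-invariant subset of the fixed locus $\cZ^{T'}$, on which $T''$ has finite stabilizers. The boundary of a small invariant neighborhood $U$ of $\cF$ contains no $T'$-fixed point. So there are a representation $V$ with $V^{T'}=0$ and an admissible equivariant map $g:U\to V$ with compact zero set. For $P\in H^*(BT)$, put
\begin{equation}\label{loc}
I(\cF,P)=\int_{[U\cap g^{-1}(0)]\virt/T''}\frac{P}{e(V)}.
\end{equation}
This is a rational function on the Lie algebra of $T'$. It makes sense because characters of $T/T'$ are nilpotent on $U$. Comparing two maps $g$ with their direct sum shows that it is independent of $g$. It is invariant under deformations in which $\cF$ sweeps out a compact open part of the fixed locus. By linear interpolation, it depends only on the restriction of \eqref{eq} to $T'$-fixed configurations.

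Let $x_1,\dots,x_n$ be a basis of $H^2(BT)$, and let $T_j$ be the subtorus $x_{j+1}=\dots=x_n=0$. The following is the formula of Guillemin and Kalkman (\cite{GuK}) in our setting.

\begin{lemm}\label{kalk}
Suppose that one unknown $\rho$ ranges over $[0,\infty)$. Let $\cF$ be compact, open and invariant in $\cZ^{T_{j-1}}$. Suppose that the connected stabilizers on $\cF$ are $T_{j-1}$, except on a subset $\cF'\subset\{\rho>0\}$ where they are $T_j$. Then $I(\cF|_{\rho=0},P)$ is a universal nonzero multiple of $\Res_{x_j=0}I(\cF',P)$.
\end{lemm}
\begin{proof}
Choose $U$ and $g$ for $\cF$. If $U$ is small, there is also an equivariant map $g'$ to the unit ball of a representation $V'$ of $T/T_{j-1}$ with $(V')^{T_j}=0$, which has norm one at $\rho=0$ and vanishes only near $\cF'$. Divide $[g^{-1}(0)]\virt$ by a complement of $T_j$, cap with an equivariant class, and push forward by $g'$. By the Thom isomorphism, the result is determined by its restriction to $g'=0$. Its boundary comes from $\rho=0$. Integration over the weighted projective space of $V'$ is, up to the constant from the isogenies, $\Res_{x_j=0}(\,\cdot\,/e(V'))$. Apply this to each term in the expansion of $P/e(V)$, and use $(g,g')$ to compute $I(\cF',P)$.
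\end{proof}

\section{Local invariants}\label{s3}

In this section we define the contribution of a sum of line bundles. We show that it depends only on characteristic numbers and that it satisfies blow-up equations.

\subsection{Definition}
Let $y_0$ be an abelian configuration: $E=L_0\oplus\dots\oplus L_n$, the connection is diagonal, and $\psi_j$ takes values in $L_j$. For a weight function $\varphi\ge0$ on $X$ and any $y$, consider the operator
\begin{equation}\label{frame}
u\longmapsto \varphi(x)\int_X\varphi(x')P_{xx'}u(x')\,dx'\qquad\text{on }L^2(E\otimes L_j^{-1}),
\end{equation}
where $P_{xx'}$ is transport along the minimal geodesic. Assume that for $i\ne j$ the bundle $L_i\otimes L_j^{-1}$ has nontrivial holonomy around some geodesic triangle with vertices in $\{\varphi>0\}$. Then at $y_0$ the largest eigenvalue $\|\varphi\|^2_{L^2}$ is simple. The operator is weakly continuous in the Hilbert-Schmidt norm, so the top eigenline persists on a weak neighborhood of $y_0$.

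A \emph{framing} is a choice of unit vectors $\xi_1,\dots,\xi_n$ in these lines. Framed configurations are spanned. The $j$-th factor of $T$ rotates both $\xi_j$ and $\psi_j$, and the fixed points are the abelian configurations. Write $a_1,\dots,a_n$ for the weights of $L_1,\dots,L_n$, and put
\[a_0=-a_1-\dots-a_n,\qquad x_j=a_j-a_0.\]

A \emph{local problem} is an equivariant equation \eqref{eq} near $y_0$, with invariant parameters and invariant $f$, for which $y_0$ is a nondegenerate isolated solution among abelian configurations. Allow charges up to $\kappa(y_0)+\ell$, and let $\sm_\ell=I(\{y_0\},1)\in\QQ(x)$. Define
\[Z=\sum_{\ell\ge0}q^\ell\,\sm_\ell/\sm_0.\]
It is homogeneous of degree zero when $\deg x_j=1$ and $\deg q=n+2$.

\begin{lemm}
The series $Z=Z(X)$ depends only on $X$, the $\fs_j$ and the topological line bundles $L_i$. It is unchanged by twisting all $L_i$ by a line bundle and all $\fs_j$ by its inverse.
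\end{lemm}
\begin{proof}
Admissible sections span the fibers of $E$ at $y_0$. Hence an admissible forcing term makes any $y_0$ a solution. Differentials of invariant admissible functions separate the abelian tangent vectors modulo gauge. Products of such functions with admissible sections therefore approximate any finite rank change of the abelian linearization. After adding real parameters or equations, we can make this linearization invertible. So local problems exist.

Given two of them, join the metrics, connections, weight functions and points $y_0$ by paths. The same construction along the path joins the two problems, after adding pairs consisting of a parameter $v$ and an equation $\pm v=0$. The fixed point stays isolated by the implicit function theorem, since abelian configurations do not bubble. So all $\sm_\ell$ agree up to a common sign. The last assertion is clear.
\end{proof}

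\subsection{Cutting and pasting}
Let $Y=S^1\times S^2$. Let $X_1,X_1'$ and $X_2,X_2'$ be compact connected manifolds with boundary $Y$ and $-Y$ respectively. Suppose that they carry data $(L_i,\fs_j)$ which are identified with the trivial data along the boundary.

\begin{prop}\label{skk}
$Z(X_1\cup X_2)\,Z(X_1'\cup X_2')=Z(X_1\cup X_2')\,Z(X_1'\cup X_2)$.
\end{prop}
\begin{proof}
\emph{Step 1: the cylinder.} Give $Y$ a product metric. Let $B$ be a diagonal flat $SU(N)$ connection whose holonomy has distinct eigenvalues. Choose a small class function with a nondegenerate critical conjugacy class at this holonomy. Evaluate it on the holonomy around $S^1$, average over $S^2$, and add the result to the Chern-Simons functional. Then $B$ is a nondegenerate critical point whose stabilizer is a maximal torus. On $\RR\times Y$ we use the gradient flow equation together with $D_A\psi_j=0$. The scalar curvature is positive and $F_A^+$ is small. So the maximum principle bounds the spinors on a neck by their boundary values.

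Apply \eqref{frame} with the translates $\varphi_t$ of a bump function on $\RR$. The eigenlines depend smoothly on $t$ inside one Hilbert space. Orthogonal projection defines a connection on them, which transports framings along the cylinder admissibly. Choose an admissible function $\epsilon(t)\ge0$ of the connection near time $t$, given by the same rule for all $t$ and vanishing near $B$. We arrange that where $\epsilon\le1$ the eigenlines are defined and $B$ is the only critical point.

A \emph{trajectory} will mean a nonconstant framed solution of finite energy with $\epsilon\le1$ at all times. It runs from $B$ to $B$, so it has charge $k\ge1$ and index $(2N+2)k$. It is not $T$-fixed, since line bundles which are trivial on $S^2$ carry no charge.

\emph{Step 2: the local problem.} Attach a half-cylinder to each of the four pieces and extend $B$ to an abelian connection. Add admissible terms on a compact part so that this connection, with $\psi=0$, is a nondegenerate isolated abelian solution. Choose a weak neighborhood of it, defined by finitely many admissible functions of a compact part, whose closure contains no other abelian solution.

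Let $X_R$ be the disjoint union of the two closed manifolds on either side of the asserted identity, with necks of length $R$. Frame each component on its first piece and transport the framing across the neck. Let $U_R$ be the set where the four pieces lie in the chosen neighborhoods and $\epsilon<1$ along the necks. Allow a total excess charge at most $\ell$. For large $R$, the only abelian solution in $U_R$ is the glued background, and it is nondegenerate.

As $R\to\infty$, solutions in $\overline U_R$ subconverge to a \emph{broken solution}, consisting of four framed solutions on the pieces and at most $\ell$ trajectories (\cite[Ch.~5]{D2}, \cite[\S3]{KM}). For the map $g$ in \eqref{loc} we use two kinds of functions of nonzero weight. The first kind depend on a compact part of one piece. The second kind are integrals $\int\gamma(t)\,dt$ over both necks, where $\gamma(t)$ depends on a bounded window around $t$, is given by the same rule for all $t$, and vanishes near $B$. These are additive under breaking.

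Consider a broken solution which is a limit of points of $\partial U_R$. If one of its four pieces is not abelian, some function of the first kind is nonzero on it. Otherwise it contains a trajectory. Push Lebesgue measure forward to the translates of its trajectories. The resulting measure is not $T$-invariant, since translations act properly and an orbit of $T$ of positive dimension cannot lie in finitely many translation orbits. So some function of the second kind is nonzero. By compactness, one finite collection $g$ has no zero on $\partial U_R$ for all large $R$ and for both gluings.

\emph{Step 3: counting.} The coefficient of $q^\ell$ in $(\sum q^k\sm_k)(\sum q^k\sm_k')$, multiplied by $e(V)$, is a polynomial. Each of its coefficients counts the solutions of an index zero problem over a product of linear subspaces of $S_M/T$. Perturb this problem equivariantly, depending on the point of $S_M$, in three ways: on compact parts of the pieces; in the equation $g=0$; and along the necks, by a translation invariant rule which vanishes near $B$. A window on which the last perturbation is nonzero has energy bounded below. So if this perturbation is small, it is absorbed in the energy identity. Compactness then persists, and trajectories still have positive charge.

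For generic perturbations, the space of four pieces together with pairwise distinct trajectories, counted with given multiplicities, is cut out transversally. Indeed admissible functions separate distinct trajectories and distinct translates of one trajectory, so they can be perturbed independently. Suppose that the pieces have total excess charge $\ell-k$, and that there are $r$ distinct trajectories of charges $k_1,\dots,k_r$. Then $\sum k_i\le k$, and modulo translations this space has dimension
\[-(2N+2)k+\sum_{i=1}^r\big((2N+2)k_i-1\big).\]
This is negative unless $k=r=0$. Hence there are finitely many broken solutions, each consisting of four pieces with no loss of charge, and they are regular. By compactness, finitely many perturbing terms suffice to achieve this.

The gluing theorem for regular solutions with a nondegenerate limit (\cite[Ch.~4]{D2}) now applies. Near these solutions the extra terms depend only on compact parts of the pieces, and the Dirac operators on $Y$ are invertible. The gluing parameter in the stabilizer of $B$ is determined by matching the framings. So for large $R$ the solutions on $X_R$ correspond bijectively to the broken solutions, and the signs agree up to one overall sign by excision. The set of broken solutions is the same for the two gluings. Dividing by the term with $\ell=0$ proves the proposition.
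\end{proof}

\begin{theo}\label{univ}
The series $\log Z(X)$ is an affine linear function of $e(X)$, $\sigma(X)$ and the intersection numbers of the classes $c_1(L_i)$ and $c_1(\fs_j)$.
\end{theo}
\begin{proof}
This is the cut and paste argument of \cite{KKNO}. By Proposition \ref{skk}, surgery on a circle multiplies $Z$ by $Z(S^4)/Z(S^1\times S^3)$. It raises $e$ by two. Hence $\log Z$, corrected by a multiple of $e$, is invariant under such surgeries and their inverses.

A bordism between connected manifolds can be changed, by surgery on circles, to one with only handles of index 2 and 3. The line bundles and $Spin^c$ structures extend over these surgeries. So the corrected function is defined on $\Omega_4^{Spin^c}(K(\ZZ^{2n},2))$. Apply Proposition \ref{skk} to the sum of two manifolds along circles, which is bordant to their union. It shows that the function is additive after subtracting $\log Z(S^1\times S^3)$. Rationally, this bordism group is detected by the signature and the intersection numbers.
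\end{proof}

\subsection{Blow-up equations}
Let $X$ be almost complex, and let $\fs_j$ be the canonical $Spin^c$ structure twisted by a line bundle $M_j$. We write line bundles additively and put $\chi(D)=\chi+\frac12D(D-K)$. By the index theorem, $\sm_0$ is the sign of the abelian solution times
\[Z^0=\prod_{0\le i\ne j\le n}(a_i-a_j)^{\chi(L_i-L_j)}\prod_{j=1}^n\prod_{i\ne j}(a_i-a_j)^{-\chi(L_i+M_j)}.\]
Let $\hat X=X\#\CPb$ have exceptional class $C$ and data $L_i+l_iC$, $M_j+u_jC$. By Theorem \ref{univ}, the series
\[W(l,u)=q^{\sum_i\binom{l_i}2}\,\frac{Z^0(\hat X)Z(\hat X)}{Z^0(X)Z(X)}\]
does not depend on $X$. Write $1_S$ for the indicator vector of a set $S$.

\begin{prop}\label{blow}
Let $m\in\{0,1,2\}$, $S\subset\{1,\dots,n\}$, $u=1_S$ and $d=m(N-m-|S|)$. Sum $W(l,u)$ over all $l$ with $\sum l_i=m$ and $l_j+u_j\in\{0,1\}$ for $1\le j\le n$. The sum is zero if $d>0$, and it is an integer if $d=0$.
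\end{prop}
\begin{proof}
Choose a local problem on $X$, with $U$ and $g$ as in \eqref{loc}, whose framing and admissible terms involve only the complement of a ball. On this ball let the background be flat with $\psi=0$. Attach $\CPb$ there through a long neck, with the Fubini-Study metric and anti-self-dual reference connections. The same $U$ and $g$ define a problem on $\hat X$. On the neck and on $\CPb$ the connection is anti-self-dual and the scalar curvature is positive, so the spinors there are bounded by their boundary values. Thus the zero set of $g$ is compact for a long neck.

There is one fixed point for each $l$ allowed by the charge. Its abelian index is $-2\sum_j\binom{l_j+u_j}2$. If this is negative, an invariant perturbation removes the point. Otherwise the point is nondegenerate, with the same sign as on $X$. By \eqref{loc}, the generating series of the equivariant counts on $\hat X$ is the one on $X$ multiplied by the sum in the statement.

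Now compute each coefficient as an index zero count, using a generic perturbation on $X$ alone, and stretch the neck. The charge lost from $X$ is nonnegative and congruent to $\kappa_0=m(N-m)/2N$ modulo one. Since $\kappa_0<1$, it is $\kappa_0+k$ with $k\ge0$. Framed instantons of charge $\kappa_0$ on $\CPb$ have complex dimension $m(N-m)$, and their Dirac operators have total index $-m|S|$. So the limit on $X$ has index $-2d-(2N+2)k$. For $d>0$ there are no limits, and the count is zero.

For $d=0$ the limits are the finitely many regular solutions counted on $X$. The framed instantons of charge $\kappa_0$ on $\CPb$ form a compact regular moduli space. Their Dirac operators are injective, so the cokernels form a bundle over it. By the connected sum theorem (\cite[\S7.2]{DK}), the solutions near each limit are the zeros of a section of this bundle. So every count is multiplied by its Euler number.
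\end{proof}

\section{Mochizuki's formula for symplectic four-manifolds}\label{s4}

In this section $(X,\omega)$ is a minimal symplectic four-manifold with $b^+>1$. We express instanton invariants of $X$ in terms of the local invariants of \S\ref{s3}.

\subsection{Seiberg-Witten invariants}\label{s41}
Fix a generic compatible almost complex structure $J$ and its metric. An irreducible $J$-holomorphic curve $C$ satisfies $C^2\ge KC$ by genericity and $C^2+KC\ge-2$ by adjunction. Minimality then gives $C^2\ge0$. Let $\mathcal B$ be the set of classes $\beta$ such that both $\beta$ and $\beta'=K-\beta$ are represented by possibly empty $J$-holomorphic curves. It is finite, since the areas are bounded. By positivity of intersections,
\begin{equation}\label{pos}
\beta_1\beta_2\ge0\quad\text{for all }\beta_1,\beta_2\in\mathcal B.
\end{equation}

Let $\mu(\phi)\in\Lambda^+\otimes\mathfrak u(E)$ be the usual quadratic term. For each $\beta\in H^2(X,\ZZ)$ consider the Seiberg-Witten equations on the line bundle $\beta$,
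\begin{equation}\label{sw}F^+=\mu(\phi)+\eta_\beta,\qquad D\phi=0.\end{equation}
Taubes proved that if there are solutions for arbitrarily large perturbations in the direction of $\omega$, then $\beta$ is represented by a $J$-holomorphic curve (\cite{T2}). By this theorem and its conjugate, for $\beta\notin\mathcal B$ there is an open set of $\eta_\beta$ for which \eqref{sw} has no solution. For $\beta\in\mathcal B$ the expected dimension is $-\beta\beta'\le0$.

We choose generic $\eta_\beta$ accordingly. Then there are finitely many solutions in all. They are nondegenerate, and their classes satisfy $\beta\in\mathcal B$ and $\beta\beta'=0$. Their signed counts satisfy $SW(0)=\pm1$ and $SW(\beta')=(-1)^\chi SW(\beta)$ (\cite{T1,Wi}).

Let $M_1,\dots,M_n$ be line bundles such that
\begin{equation}\label{cross}
\chi(\beta+M_k-M_j)\le0\qquad\text{for }\beta\in\mathcal B\text{ and }j\ne k.
\end{equation}
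A Dirac operator of nonpositive index is injective for a generic connection (\cite{Ma}). We choose the connections on the $M_k$ so that this holds for every solution of \eqref{sw} twisted by $M_k-M_j$, $j\ne k$.

\subsection{Instanton invariants}
For a spinor $\psi_k$ with $\|\psi_k\|_{L^2}=1$, put
\[G_k(x)=\int_XP_{xx'}\,\operatorname{tr}_{S^+}\!\big(\psi_k\psi_k^*\big)(x')\,P_{xx'}^*\,dx'\in\operatorname{End}E_x.\]
This is admissible and nonnegative, and has trace one at every point. It is supported in any parallel subbundle containing $\psi_k$. If $\psi_k$ lies in a parallel line bundle, $G_k$ is the projection onto it.

Choose small $\eta_1,\dots,\eta_n\in\cH^+$ which are linearly independent over $\QQ$ modulo $2\pi iH^2(X,\QQ)^+$. Let $\cQ$ be the countable $\QQ$-span of all these classes. We may assume that the harmonic part of each $\eta_\beta$ lies on no line through two points of $\cQ$. For a bundle of rank $N-j+1$ with spinors $\psi_j,\dots,\psi_n$, consider
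\begin{equation}\label{base}
F_A^+=\tau+\sum_{k\ge j}\eta_kG_k,\qquad D_A\psi_k=0,\qquad\|\psi_k\|_{L^2}=1.
\end{equation}
Call a configuration \emph{decomposable} if it has a nontrivial parallel splitting with each spinor in one summand. Taking the harmonic part of the trace on each summand shows that \eqref{base} has no decomposable solutions.

Take $j=1$ and fix $c=c_1(E)$ and $\kappa$. The solution space is compact and spanned, and $T$ acts on it with finite stabilizers. Let $\cM$ be the quotient. Its complex virtual dimension is $v+\sum(I_k-1)$, where
\[v=2N\kappa-(N^2-1)\chi,\qquad I_k=\chi(E\otimes M_k).\]
For a homogeneous polynomial $P(a_1,\dots,a_n)$ of this degree, let
\[D(P)=\int_{[\cM]\virt}P.\]
Since $b^+>1$, generic paths of metrics and forms $\eta_k$ avoid decomposable solutions. So $D(P)$ is independent of these choices. By the Chern-Weil formula,
\begin{equation}\label{bog}D(P)=0\quad\text{if }\kappa<0.\end{equation}

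\subsection{Splitting off a line bundle}
Let $j\le n$. Introduce an unknown $\rho\ge0$ and replace the first equation of \eqref{base} by
\begin{equation}\label{cob}
F_A^+=\tau+\sum_{k\ge j}\eta_kG_k+\rho\,\mu(\psi_j)+p.
\end{equation}

\begin{lemm}\label{split}
There is a bounded $T$-invariant admissible term $p$, built from $\rho$, $\tau$ and transports of the spinors and vanishing at $\rho=0$, with the following properties.
\begin{enumerate}
\item The solution space of \eqref{cob} is compact.
\item The decomposable solutions are exactly the sums $L\oplus E'$ in which $L$ is a line bundle, $(L+M_j,\sqrt\rho\,\psi_j)$ solves \eqref{sw}, and $(E',\psi_{j+1},\dots,\psi_n)$ solves \eqref{base}.
\item On nearby split configurations, \eqref{cob} is the product of these two equations.
\end{enumerate}
\end{lemm}
\begin{proof}
\emph{Compactness.} This holds for every bounded $p$. Put $\phi=\sqrt\rho\,\psi_j$. The harmonic part of the trace of \eqref{cob} shows that, up to a bounded term, $-\tau$ is the orthogonal projection of $\mu(\phi)$ to the scalar harmonic forms. The Weitzenb\"ock formula therefore gives $\|\mu(\phi)_0\|_{L^2}^2\le C\|\phi\|_{L^2}^2$ for the trace-free part $\mu(\phi)_0$.

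In rank at least two we have $|\mu(\phi)_0|\ge C^{-1}|\phi|^2$. Indeed, write $\phi=(\phi_1,\phi_2)$ at a point. If $\phi_1\phi_2^*$ and $\phi_1\phi_1^*-\phi_2\phi_2^*$ are both scalar, then $\phi=0$. So $\|\phi\|_{L^4}$, $\rho$ and $\tau$ are bounded in terms of the rank, $c_1$ and $\sup|p|$. The maximum principle bounds $|\phi|$, and Lemma \ref{cpt} applies.

\emph{Types.} Let $E^\flat$ be the smallest parallel subbundle containing $\psi_j$ such that every spinor lies in it or in its orthogonal complement. Let $S$ index the spinors in $E^\flat$. Their transports span $E^\flat$. The \emph{size} of a configuration is $(\operatorname{rk}E^\flat,|S|)$, ordered lexicographically, and its \emph{type} is $(\operatorname{rk}E^\flat,S,c_1(E^\flat))$. By Lemma \ref{cpt}, the size cannot increase in a weak limit, and the type is eventually constant if the size is preserved. A compact set contains finitely many types.

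We add terms to $p$ successively, always with values in $\mathfrak u(E^\flat)$. Then the complement of $E^\flat$ satisfies the equations of \eqref{base}. If it is nonzero, $\tau$ lies in $\cQ$ and is determined by the type. At each step the cutoff functions are chosen on a set $\cY_R$ which contains all solutions of the next equation.

\emph{Rank one.} Start with $p=0$. Consider the finitely many classes $\beta=c_1(L)+M_j$ which lie in $\mathcal B$ or occur for a solution with $E^\flat=L$ of rank one. Put
\[p_\beta=(\eta_\beta-F^+_{M_j})G_j-G_j\Big(\tau+\sum_{k\ge j}\eta_kG_k\Big)G_j.\]
Let $\cK_\beta$ be the compact set of solutions with $p=tp_\beta$, $0\le t\le1$, for which $E^\flat$ is a line bundle of class $\beta-M_j$. By the choice of the $\eta_k$ and $\eta_\beta$, it misses $\rho=0$. Choose a cutoff $\theta_\beta$ equal to one near $\cK_\beta$. Let it vanish at $\rho=0$, for large $\tau$, and where $E^\flat$ is a line bundle of another class. Set $p=\sum\theta_\beta p_\beta$.

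A solution with $E^\flat$ of rank one now lies in some $\cK_\beta$. So $\theta_\beta=1$, and the equation on $E^\flat$ is \eqref{sw}. By the injectivity in \S\ref{s41}, no other spinor lies in $E^\flat$. These are the solutions in (2).

\emph{Higher rank.} Suppose that all unwanted decomposable solutions below a given size have been removed, where the rank in this size is at least two. Choose $\eta\in\cH^+$ with $\RR\eta\cap\cQ=0$ and $\eta\ne0$. For each type of this size which occurs among the decomposable solutions, consider the configurations with a splitting $E_1\oplus E_2$ of that type which solve \eqref{cob} with $p+t\eta\Pi_{E_1}$, $t\ge0$. Here $\Pi$ denotes orthogonal projection.

The estimate above, applied to $E_1$, bounds $\tau+t\eta$. Since $\tau$ is determined by $E_2$, we have $t<t_0$ for some $t_0$, and these configurations form a compact set $\cK$. If $\rho=0$ or $E_1\ne E^\flat$, taking traces gives $t\eta\in\cQ$ and so $t=0$. We would then have a decomposable solution of \eqref{base}, or a solution of smaller size with decomposable complement. Neither exists. So $\rho>0$ and $E_1=E^\flat$ on $\cK$.

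Choose a cutoff $\theta$ equal to one on $\cK$. Let its support avoid $\rho=0$, the smaller sizes, and the other types of this size. Finitely many nonzero inner products of transported spinors witness on $\cK$ that the spinors indexed by $S$ lie in $E^\flat$. We support $\theta$ where they still do so. Let $w_a$ be the transports of these spinors, and put $\Pi_i=h(i\sum_{a\le i}w_aw_a^*)$, where $h$ is smooth with $h(0)=0$, $0\le h\le1$ and $h=1$ on $[1,\infty)$. Add the terms $t_0\theta\eta\Pi_i$ to $p$.

We claim that for large $i$ there is no solution of the given size. At such a solution some $\theta$ must be nonzero, since otherwise it lies in some $\cK$ with $t=0$. A sequence of them with $i\to\infty$ therefore has a limit in the support of $\theta$, and the limit has the same type. Along the sequence $\Pi_i\to\Pi_{E^\flat}$ almost everywhere. So the limit lies in $\cK$ with $t=t_0\theta=t_0$, a contradiction. Finitely many steps complete the proof.
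\end{proof}

\subsection{The formula}
For $\vec\beta=(\beta_1,\dots,\beta_n)$, put
\[L_j=\beta_j-M_j,\qquad L_0=c-\sum_{j\ge1}L_j,\qquad \ell=\tfrac12\sum_{i\ge0}L_i^2-\ch_2(E),\]
and let $\mathsf Z_{\vec\beta}=q^{-\ell}Z^0Z$ and $SW(\vec\beta)=\prod SW(\beta_j)$. Write $\Res$ for the coefficient of $q^0x_1^{-1}\cdots x_n^{-1}$, where rational functions are expanded in $|x_1|\gg\dots\gg|x_n|$. The symbol $\doteq$ means equality up to a nonzero factor independent of $P$.

\begin{theo}\label{moch}
If \eqref{cross} holds, then $D(P)\doteq\sum_{\vec\beta}SW(\vec\beta)\Res\big(P\,\mathsf Z_{\vec\beta}\big)$.
\end{theo}
\begin{proof}
Fix solutions of \eqref{sw} in classes $\beta_1,\dots,\beta_{j-1}$. On the bundle $E$ of rank $N$, with harmonic spinors of norm one, consider
\[F_A^+=\tau+\sum_{i<j}(\eta_{\beta_i}-F^+_{M_i}-\tau)G_i+\sum_{k\ge j}\eta_kG_k+\sum_{i\le j}\rho_i\mu(\psi_i)+p,\]
with $p$ from Lemma \ref{split}. On the $T_{j-1}$-fixed configurations $L_1\oplus\dots\oplus L_{j-1}\oplus E'$, this is the product of the equations \eqref{sw} with \eqref{cob} for $E'$. Let $\cF_j$ be the compact set of fixed solutions whose first factors are the chosen ones. Truncating the unbounded terms away from $\cF_j$ puts the equation in the form \eqref{eq}.

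The spinors span any summand which is not decomposable, so all points of $\cF_j$ are spanned. By Lemma \ref{split}(2), Lemma \ref{kalk} applies with $\rho=\rho_j$. By Lemma \ref{split}(3) and \S\ref{s23}, it expresses $I(\cF_j|_{\rho_j=0},P)$ as a universal multiple of the sum of the residues of $I(\cF_{j+1}|_{\rho_{j+1}=0},P)$, over all solutions of \eqref{sw} in the $j$-th place.

For $j=1$ we start from $D(P)$. After $n$ steps the remaining bundle is $L_0$. Its equation $F^+=\tau$ has a unique nondegenerate solution, because $\alpha$ is coexact. So we reach isolated nondegenerate abelian configurations, whose signs are the products of the Seiberg-Witten signs.

For generic connections on the $M_k$, the framing \eqref{frame} is defined near these points. We fix the phase of $\xi_j$ by requiring $\langle\psi_j,\xi_j\otimes\psi_j^0\rangle_{L^2}>0$, where $\psi_j^0$ is the spinor at the fixed point. This gives a local problem, whose contribution is $P\sm_\ell$.
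\end{proof}

\section{Evaluation of the local invariants}\label{s5}

In this section we compute $\mathsf Z_{\vec\beta}$ in suitable coordinates and prove Theorem \ref{second}.

\subsection{An explicit function}
Let $z_1,\dots,z_n$ be variables and let $Y(\zeta)=\zeta^{-N}\prod_k(1-z_k\zeta)$. Define $\zeta_1,\dots,\zeta_n$, up to order and inversion, by
\begin{equation}\label{nodes}
Y(\zeta)-Y(\zeta^{-1})=(\zeta^{-1}-\zeta)\prod_j(\zeta+\zeta^{-1}-\zeta_j-\zeta_j^{-1}).
\end{equation}
Putting $\zeta=z_k$, and using $Y(\zeta_j)=Y(\zeta_j^{-1})$, we get
\begin{equation}\label{result}
\prod_j(1-z_k\zeta_j)(1-z_k/\zeta_j)=\prod_{l\ne k}(1-z_kz_l),\qquad \prod_jY(\zeta_j)=\pm\prod_{k<l}(1-z_kz_l).
\end{equation}
Let $\fm$ be the set of series $f_1+f_2+\cdots$ in which $f_i$ is a homogeneous rational function of $z$ of degree $-2i$. In this section we take the roots $\zeta_j\in z_j^{-1}(1+\fm)$.

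For an almost complex $X$ and classes with $\beta_j\beta_j'=0$, define
\begin{equation}\label{theta}
\begin{split}
\Theta_{\vec\beta}={}&\prod_j\zeta_j^{c(\beta_j-\beta_j')}\prod_{j,k}(1-z_k\zeta_j)^{M_k\beta_j}(1-z_k/\zeta_j)^{M_k\beta_j'}\\
&\times\prod_{j\le k}(1-\zeta_j\zeta_k)^{\beta_j'\beta_k'}(1-\zeta_j^{-1}\zeta_k^{-1})^{\beta_j\beta_k}\prod_{j\ne k}(1-\zeta_k/\zeta_j)^{\beta_j\beta_k'}.
\end{split}
\end{equation}
Put $\delta=\prod_j(\zeta_j^{-1}-\zeta_j)$ and $e_{kl}=-\chi-\frac12(M_k-M_l)^2-\frac12K(M_k+M_l)$, and let
\[\mathsf F_{\vec\beta}=\prod_kz_k^{I_k}\prod_{k<l}(1-z_kz_l)^{e_{kl}}\ \delta^{-\chi}\,\Theta_{\vec\beta}.\]
By \eqref{result}, $\mathsf F$ is unchanged up to sign by the twist $c\mapsto c+N\lambda$, $M_k\mapsto M_k-\lambda$.

\begin{lemm}\label{lead}
The leading term of $\mathsf F_{\vec\beta}$ is $\pm q^{-\ell}Z^0$ evaluated at $x=z$, $q=-\prod z_k$. For fixed $E$ and $M_k$, the sign does not depend on $\vec\beta$.
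\end{lemm}
\begin{proof}
Put $\lambda_j=L_0+M_j$. Then
\[Z^0=\prod_{j\ne k}(x_k-x_j)^{\beta_j(\beta_k'+M_k-M_j)}\prod_j(-1)^{\beta_j(K-\lambda_j)}x_j^{\chi(-\lambda_j)-2\beta_j\lambda_j+\beta_j^2}.\]
By \eqref{nodes}, the leading term of $1-z_j\zeta_j$ is $(-1)^nz_j^{-n-2}\prod_kz_k\big/\prod_{k\ne j}(1-z_k/z_j)$. Substitute this and $\zeta_j\sim z_j^{-1}$ in \eqref{theta}. The exponents of $z_k-z_j$ are those above. The exponent of $z_j$ in $\Theta$ is
\[L_0(K-2\beta_j)-2M_j\beta_j+\beta_j^2+nM_jK+\textstyle\sum_k\beta_k(M_k-M_j).\]
The other factors of $\mathsf F$ contribute $\chi(\lambda_j)-\ell-(n-1)M_jK-\sum_k\beta_k(M_k-M_j)$. The total is the exponent of $x_j$ in $Z^0$ minus $\ell$, as required. Up to a constant, the sign coming from $\Theta$ has exponent $\sum_{j\le k}\beta_j\beta_k$. Up to a constant, this is congruent to $\ell+\sum\beta_j(K-\lambda_j)$ modulo two.
\end{proof}

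Let $W^*(l,u)$ be the analogue of $W(l,u)$ for $\mathsf F$, with the sign of Lemma \ref{lead}. Explicitly, put $\vartheta_j=\zeta_j$ if $l_j+u_j=0$ and $\vartheta_j=\zeta_j^{-1}$ if $l_j+u_j=1$. For $u=1_S$ and $m=\sum l_i$,
\begin{gather*}
W^*=\pm\prod_{k\in S}z_k^{-m}\prod_{k<l}(1-z_kz_l)^{u_k+u_l-u_ku_l}\cdot R(\vartheta),\\
R(\vartheta)=\frac{\prod_j\vartheta_j^m}{\prod_j\prod_{k\in S}(1-z_k/\vartheta_j)\prod_{j\le k}(1-\vartheta_j\vartheta_k)}.
\end{gather*}

\begin{lemm}\label{star}
The functions $W^*$ satisfy the conclusion of Proposition \ref{blow}.
\end{lemm}
\begin{proof}
By the Weyl denominator formula for $Sp(2n)$,
\[\sum_\vartheta R(\vartheta)=\frac{\det\big(\zeta_j^k/f(\zeta_j)-\zeta_j^{-k}/f(\zeta_j^{-1})\big)_{1\le j,k\le n}}{\det\big(\zeta_j^k-\zeta_j^{-k}\big)_{1\le j,k\le n}},\qquad f(\zeta)=\zeta^m\prod_{k\in S}(1-z_k\zeta).\]
If $d>0$, then $f$ is a combination of $\zeta,\dots,\zeta^n$, so the columns of the numerator are dependent. If $m=0$, the symplectic Cauchy identity (\cite{Su}) says that
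\[\sum_\vartheta R(\vartheta)=\prod_{k<l\text{ in }S}(1-z_kz_l)\Big/\prod_{k\in S}\prod_j(1-z_k\zeta_j)(1-z_k/\zeta_j).\]
Then $\sum W^*=\pm1$ by \eqref{result}. If $m=N-|S|$, inverting all $\vartheta_j$ and $z_k$ reduces the sum to the same identity. Its value is multiplied by $\pm\prod_Sz_k^m$, so again $\sum W^*=\pm1$.
\end{proof}

\subsection{Uniqueness}
From now on we substitute $q=-\prod z_k$.

\begin{prop}\label{uniq}
There is a substitution $x_j\in z_j(1+\fm)$ under which $W(l,u)=W^*(l,u)$ for all integral $(l,u)$ with $l_j+u_j\in\{0,1\}$.
\end{prop}
\begin{proof}
Suppose that a substitution makes $\log(W/W^*)$ vanish in degrees greater than $-2i$, and let $\varepsilon(l,u)$ be its term of degree $-2i$. We correct the $\log x_j$ in degree $-2i$ so that $\varepsilon=0$. In the linear algebra below, $x$ stands for its leading term $z$.

By Theorem \ref{univ}, $\varepsilon$ is a polynomial of degree at most two in $(l,u)$, invariant under twisting. Let $u=1_S$, and let $\Omega$ be the complement of $S$ in $\{0,\dots,n\}$. The terms of leading order in Proposition \ref{blow} are those with $l=1_J$, $J\subset\Omega$. Both $W$ and $W^*$ satisfy these equations, and the integers agree because the leading terms do. Hence
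\begin{equation}\label{lin}
\sum_{J\subset\Omega,\ |J|=m}\frac{\varepsilon(1_J,u)}{\prod_{j\in J}\prod_{k\in\Omega\setminus J}(a_k-a_j)}=0\qquad(0\le m\le\min(2,|\Omega|)).
\end{equation}
The case $m=0$ gives $\varepsilon(0,u)=0$. So
\[\varepsilon(1_J,u)=\sum_{j\in J}g_j(\Omega)+\sum_{j<k\text{ in }J}\tau_{jk},\]
where $g_j$ is affine in $1_\Omega$. The case $|\Omega|\le2$ gives $g_0(\{0\})=0$, $g_j(\{0,j\})=g_0(\{0,j\})$ and $\tau_{0j}=-2g_0(\{0,j\})$. Adding a term to $\log x_j$ subtracts it from $g_0(\{0,j\})$. We use this freedom to make all these quantities zero. Then $g_0=0$, and for $j\ge1$ we may write
\[g_j(\Omega)=x_j\sum_{k\in\Omega\setminus\{0,j\}}s_{jk}.\]

For $|\Omega|=3$, the equation with $m=1$ gives $s_{jk}=s_{kj}$, and then the one with $m=2$ gives $\tau_{jk}=0$. For $|\Omega|=4$, the equation with $m=1$ says that $(x_j-x_k)s_{jk}$ is a cocycle. So $s_{jk}=(t(x_j)-t(x_k))/(x_j-x_k)$ for a polynomial $t$ of degree $r<n$, with coefficients in $\QQ(z)$.

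For $u=0$, replacing $J$ by its complement does not change $\varepsilon(1_J,0)$. For $W$ this holds because, up to a twist, it negates all the classes on $\CPb$. For $W^*$ it inverts all $\vartheta_j$ and replaces $m$ by $N-m$, which changes $R$ only by a sign. It follows that $g_j(\{0,\dots,n\})=0$, that is, $\sum_{k\ne j}s_{jk}=0$ for $1\le j\le n$. If $r\ge1$, this sum is a polynomial of degree $r-1$ in $x_j$, whose leading coefficient is $n-r$ times that of $t$. It cannot have $n$ roots. So $t$ is constant, and all $\varepsilon(1_J,u)$ vanish.

Finally, view $\varepsilon$ as a quadratic polynomial in $\nu_j=l_j+u_j\in\{0,1\}$ and $\lambda_j=l_0+u_j$. Taking $l_0=0$, it vanishes when each $(\nu_j,\lambda_j)$ is $(0,0)$, $(1,0)$ or $(1,1)$. So it is a combination of the $\lambda_j(\lambda_j-1)$ and $\lambda_j(1-\nu_j)$. Taking $l_0=1$, it vanishes when each pair is $(0,1)$, $(1,1)$ or $(1,2)$. Hence $\varepsilon=0$.
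\end{proof}

Now return to the setting of Theorem \ref{moch}. Under this substitution, $\log(\pm\mathsf Z/\mathsf F)$ is affine linear in $\chi$ and the intersection numbers of $K$, $\beta_j$ and $L_0+M_j$. By Proposition \ref{uniq}, its linear part vanishes on the increments produced by a blow-up with $\nu_j\in\{0,1\}$. A quadratic polynomial which vanishes for all $\nu\in\{0,1\}^n$ and $\lambda\in\ZZ^n$ is a combination of the $\nu_j(1-\nu_j)$. So this linear part is a combination of $\chi$ and the $\beta_j\beta_j'$, and the latter vanish.

The monomial substitution $x=z$, $q=-\prod z_k$ is injective on monomials of degree zero in $(x,q)$. Jacobi's formula for changing variables in iterated Laurent series (\cite{Xin}) therefore turns $\Res$ into the constant term $\CT$ in $z$, with a Jacobian factor in $(1+\fm)\prod z_k$. Define
\begin{equation}\label{Phi}
\Phi=\prod_{k<l}(1-z_kz_l)^{e_{kl}}\ \delta^{2-\chi}\sum_{\vec\beta}SW(\vec\beta)\,\Theta_{\vec\beta}.
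\end{equation}
Since $\delta\in(1+\fm)\prod z_k$, there are universal series $U_0,U_1\in1+\fm$ such that
\begin{equation}\label{almost}
D(P)\doteq\CT\Big[U_0U_1^\chi\,P(a)\,\Phi\prod_kz_k^{I_k-1}\Big].
\end{equation}

\subsection{Elliptic surfaces}
It remains to find $U_0$, $U_1$ and the series $a_j$. Let $X=E(d)$, with $d>n$ even and with irreducible fibers of class $F$. Then $\chi=d$, $K=(d-2)F$ and $SW(rF)=(-1)^r\binom{d-2}r$ (\cite{FS}). For $J$ near the integrable structure, $\mathcal B$ consists of multiples of $F$ by Gromov compactness.

The orthogonal complement of $F$ and a section $\Sigma$ contains $2n$ orthogonal hyperbolic planes. Choose vectors $y_k$ of square $-d$ in the first $n$ of them, and standard bases $u_k,u_k^*$ of the others. For integers $r$ and $t_k$, put
\[c=\Sigma+rF+\textstyle\sum_ku_k^*,\qquad M_k=y_k+t_ku_k.\]
Then \eqref{cross} holds, $e_{kl}=0$ and $\sum SW(\vec\beta)\Theta_{\vec\beta}=\delta^{d-2}$. So $\Phi=1$. By varying $r$ we give $v$ any even value, and by varying the $t_k$ we then give the $I_k$ any values.

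The class $c$ is primitive. So for a generic metric and a small generic holonomy perturbation, all instantons are irreducible and regular (\cite{Kr}). We may use these data, with $\eta_k=0$, to compute $D(P)$. If $v<0$, there are no instantons and $D(P)=0$. If $v=0$, the virtual cycle is a signed number $\#$ of copies of $\prod_k\mathbb P^{I_k-1}$, understood to be empty if some $I_k\le0$.

Take $P=1$ and $v<0$ in \eqref{almost}. This shows that every term of $U_0U_1^d$ of negative degree vanishes. Using two values of $d$, we get $U_0=U_1=1$. Taking $P=1$ and all $I_k=1$ gives $\#\ne0$. Now take $P=a_j$. The case $v<0$ shows that $a_j$ has no terms of degree less than $-1$. The case $v=0$ shows that its term of degree $-1$ is a nonzero multiple of $z_j^{-1}$. We have thus obtained the precise form of Theorem \ref{second}.

\begin{theo}\label{closed}
There are universal nonzero constants $\gamma_j$ with the following property. Let $X$ be a minimal symplectic four-manifold with $b^+>1$, and suppose that \eqref{cross} holds. Then
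\[D(P)\doteq\CT\Big[P(a)\,\Phi\prod_kz_k^{I_k-1}\Big],\qquad a_j=z_j-\frac1N\sum_kz_k+\frac{\gamma_j}{z_j}.\]
\end{theo}

The expression \eqref{Phi} is symmetric in the $\zeta_j$. It is also invariant under $\zeta_j\mapsto\zeta_j^{-1}$, because $SW(\beta')=(-1)^\chi SW(\beta)$. So $\Phi$ is a rational function of $z$, and it can be computed with any choice of roots of \eqref{nodes}. Monomials of degree zero in $(x,q)$ have even degree in $z$, so
\begin{equation}\label{parity}\Phi(-z)=(-1)^v\Phi(z).\end{equation}

\begin{rema}
At $z=0$ we may take $\zeta_j=e^{i\pi j/N}$. Then \eqref{theta} becomes a product of ratios of sines, as in the conjectures of \cite{MM,G2}. For $N=2$, the expression $\Phi(0)$ is, up to a fourth root of unity, Witten's $2^{2-\chi+K^2}\sum(-1)^{c\beta}SW(\beta)$.
\end{rema}

\section{A proof of Theorem \ref{main}}

In this section we derive Theorem \ref{main} from Theorem \ref{closed} and \eqref{bog}. Blowing down does not change $\chi$, so let $X$ be minimal, and suppose that $\chi<0$. Then $X$ is neither rational nor ruled.

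If $b^+=1$, then $0\le K^2=9-4b_1-b^-$ by \cite{Liu}. So $b_1\le2$ and $\chi\ge0$. If $b^-=0$, the intersection form is diagonal by \cite{D1}. Since $K$ is characteristic, this gives $8\chi=K^2-\sigma\ge0$. We may therefore assume that $b^+>1$ and $b^->0$.

Take $c=0$ and $\kappa=-1$. Then
\[v=(N^2-1)|\chi|-2N\ge N^2/2\qquad\text{for }N\ge5.\]
Let $(M_1,\dots,M_n)$ be a large multiple of an integral point of the nonempty open cone defined by $M_k^2>0$ and $(M_k-M_l)^2<0$ for $k\ne l$. Then \eqref{cross} holds and all $I_k\ge1$. The exponents $e_{kl}$ grow quadratically, while the $M_k\beta$ grow linearly. So by \eqref{result} and \eqref{pos}, $\Phi$ is a polynomial in $z$ and the $\zeta_j^{\pm1}$. By its symmetry and \eqref{nodes}, it is a polynomial in $z$.

Let $z^r$ be a monomial of degree $v$. Apply Theorem \ref{closed} and \eqref{bog} to $P=\prod a_k^{I_k-1+r_k}$. We find that the coefficient of $z^r$ in
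\begin{equation}\label{van}
\Phi\prod_k\Big(1+\gamma_k^{-1}z_k\big(z_k-\tfrac1N\textstyle\sum_lz_l\big)\Big)^{I_k-1+r_k}
\end{equation}
is zero. This Taylor coefficient is a polynomial in $M$. It vanishes on a Zariski dense set, hence identically.

We now extract its part of top degree in $M$. Expand \eqref{van} at $z=0$, with $\zeta_j(0)=e^{i\pi j/N}$. In the logarithm of each factor, the degree in $M$ is at most the degree in $z$. The terms of \eqref{van} in which the two degrees are equal add up to $e^{Q}f(\sum z_kM_k)$, where
\begin{align*}
Q&=\sum_k\frac N{2\gamma_k}M_k^2\,z_k\Big(z_k-\frac1N\sum_lz_l\Big)+\frac12\sum_{k<l}(M_k-M_l)^2z_kz_l,\\
f(h)&=A\,e^{A'Kh}\sum_{\vec\beta}C_{\vec\beta}\exp\Big(-2i\sum_j\sin(\pi j/N)\,\beta_jh\Big).
\end{align*}
Here $A\ne0$ and $A'$ are constants, $C_{\vec0}=1$, and
\[|C_{\vec\beta}|=|SW(\vec\beta)|\prod_{j<k}\Big(\frac{\sin\frac{\pi(k-j)}{2N}}{\sin\frac{\pi(k+j)}{2N}}\Big)^{\beta_j\beta_k'+\beta_k\beta_j'}\le|SW(\vec\beta)|\]
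by \eqref{pos}. Thus the part of degree $v$ in $z$ of $e^Qf(\sum z_kM_k)$ vanishes for all complex $M$.

Since $n\ge3$, two of the $\gamma_k$ have nonzero sum, say $\gamma_1$ and $\gamma_2$. Take $z=(t,-t,0,\dots,0)$, $M_1=h+\lambda$ and $M_2=\lambda$. Then $\sum z_kM_k=th$, while $Q/t^2$ is a nonconstant polynomial in $\lambda$. So the Taylor coefficients of $f(th)$ vanish in degrees $v,v-2,v-4,\dots$. By \eqref{parity}, those of the other parity vanish as well. Hence $f(th)=O(t^{v+1})$.

Let $h$ be a multiple of $[\omega]$ with $\beta h\ge1$ for all nonzero $\beta\in\mathcal B$. We have shown that
\[g_N(t)=\sum_{\vec\beta}C_{\vec\beta}\exp\Big(-tN\sum_j\sin(\pi j/N)\,\beta_jh\Big)\]
vanishes at $t=0$ to order at least $N^2/2$. On $|t|=1$ we have $|g_N|\le e^{CN^2}$, with $C$ independent of $N$. By the Schwarz lemma, $g_N\to0$ on a fixed disc around $t=0$ as $N\to\infty$.

On the other hand, $N\sin(\pi j/N)\ge2\min(j,N-j)$. So for $\operatorname{Re}t>0$,
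\[|g_N(t)-1|\le\prod_{j\ge1}\Big(1+e^{-2j\operatorname{Re}t}\sum_\beta|SW(\beta)|\Big)^2-1.\]
Thus the $g_N$ are locally uniformly bounded on the right half-plane. By Vitali's theorem they tend to zero on all of it. But the same inequality gives $|g_N(t)-1|<1/2$ for all $N$ when $t$ is large. This contradiction proves Theorem \ref{main}.\qed

\end{document}
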